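\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbf R}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Isom}{Isom}

\title{A Uniform Multiplicative Gap in Volume Rigidity for\\ Representations of Congruence Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq4$ we find $\varepsilon_n>0$ with the following property: if
$M=\Gamma\backslash\HH^n$ has finite volume and $\lambda_1(M)\geq n-2$, then every representation
$\Gamma\to\Isom^+(\HH^n)$ of volume larger than $(1-\varepsilon_n)\Vol(M)$ is conjugate to the lattice
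embedding. By a theorem of Bergeron and Clozel this applies to all non-trialitarian congruence lattices.
The conclusion fails for general arithmetic lattices. We deduce it from a strengthening of volume
rigidity valid for all lattices, which bounds the loss of volume from below by the size of a region of $M$
with Dirichlet eigenvalue less than $n-2$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Gromov and Thurston showed that a map $f:M\to N$ between closed oriented hyperbolic manifolds of
dimension $n\geq3$ satisfies $|\deg f|\Vol(N)\leq\Vol(M)$, and that equality forces $f$ to be homotopic
to a local isometry \cite[Chapter~6]{Thurston}. This contains Mostow Rigidity, and it is in turn a special
case of a theorem on representations. Let $i:\Gamma\hookrightarrow G:=\Isom^+(\HH^n)$ be a lattice and
$M=\Gamma\backslash\HH^n$. Every representation $\rho:\Gamma\to G$ has a volume $\Vol(\rho)$. For compact
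$M$ it is the integral of the volume form pulled back by an equivariant map, and in general we use the
definition of Bucher, Burger and Iozzi \cite{BBI}. The volume rigidity theorem \cite[Theorem~1]{BBI}
says that the \emph{deficit}
\[
D(\rho):=\Vol(M)-|\Vol(\rho)|
\]
is non-negative, and vanishes only if $\rho$ is conjugate to $i$ by an isometry. Earlier versions are due to
Dunfield \cite{Dunfield}, Francaviglia--Klaff \cite{FK} and Besson--Courtois--Gallot \cite{BCG07}.

Later work asked how small a positive deficit can be. For a fixed lattice, Francaviglia and Savini
\cite{FS} proved that representations whose deficit tends to zero converge to $i$ up to conjugation. If
$n\geq4$, then $\Vol$ takes finitely many values \cite{Reznikov,KK}, so there is a gap depending on
$\Gamma$. If moreover $n$ is even, the integrality theorem of \cite{BBI2} bounds a positive deficit from
below by a constant depending on $n$, for torsion free $\Gamma$. Gap theorems for maps between
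Riemannian manifolds, under bounds on the geometry, are proved in \cite{Connell,BBCG}. None of these
results bounds the ratio $D(\rho)/\Vol(M)$ from below as the volume grows.

We prove such a bound under a spectral condition. Let $\lambda_1(M)$ be the bottom of the spectrum of the
Laplacian on the functions of mean zero in $L^2(M)$. Lattices may have torsion and need not be cocompact.

\begin{theorem}\label{thm:gap}
For every $n\geq4$ there is $\varepsilon_n>0$ with the following property. Let
$i:\Gamma\hookrightarrow G$ be a lattice with $\lambda_1(M)\geq n-2$, and let $\rho:\Gamma\to G$ be any
representation. Then either $\rho$ is conjugate to $i$ by an isometry, or
\[
|\Vol(\rho)|\leq(1-\varepsilon_n)\Vol(M)\,.
\]
\end{theorem}

Using Arthur's classification, Bergeron and Clozel \cite{BC} proved that $\lambda_1(M)\geq n-2$ for every
congruence arithmetic lattice with $n\geq4$, the trialitarian lattices in dimension $7$ being excluded.
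The value $n-2$ belongs to the automorphic spectrum \cite{BLS}, so it matters that
Theorem~\ref{thm:gap} allows equality.

\begin{corollary}\label{cor:congruence}
Let $n\geq4$ and let $\Gamma<G$ be a congruence arithmetic lattice, non-trialitarian if $n=7$. Every
$\rho:\Gamma\to G$ with $|\Vol(\rho)|>(1-\varepsilon_n)\Vol(M)$ is conjugate to $i$ by an isometry.
\end{corollary}

The constant depends neither on the level nor on the number field. Applying this to the
representation induced by a map gives a gap in the Gromov--Thurston inequality.

\begin{corollary}\label{cor:degree}
Let $f:M\to N$ be a map between closed oriented hyperbolic $n$-manifolds, with $M$ as in
Theorem~\ref{thm:gap} or Corollary~\ref{cor:congruence}. If $f$ is not homotopic to a local isometry, then
$|\deg f|\leq(1-\varepsilon_n)\Vol(M)/\Vol(N)$.
\end{corollary}

For $n=3$, Corollary~\ref{cor:congruence} is false because of Dehn filling. For $n\geq4$ one might hope
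to drop the spectral condition. This is impossible, even among closed arithmetic manifolds with
$\lambda_1$ bounded away from zero (Proposition~\ref{prop:fold}). The following statement holds for every
lattice, and Theorem~\ref{thm:gap} is a consequence of it.

\begin{theorem}\label{thm:main}
For every $n\geq4$ there are $\delta_n,C_n>0$ with the following property. Let
$i:\Gamma\hookrightarrow G$ be any lattice and $\rho:\Gamma\to G$ a representation that is not conjugate
to $i$ by an isometry. Then there is a non-zero bounded Lipschitz function $f$ on $M$ such that
\[
\Vol\{f\neq0\}\leq C_n\,D(\rho)\qquad\text{and}\qquad
\int_M|\nabla f|^2\leq(n-2-\delta_n)\int_M f^2\,.
\]
\end{theorem}

\begin{corollary}\label{cor:inj}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq4$ and injectivity radius $r\geq1$. If $\rho$
is not conjugate to $i$, then $D(\rho)\geq c_ne^{(n-2)r}$, where $c_n>0$ depends only on $n$.
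\end{corollary}

Our constants come from a compactness argument and are not explicit. We do not determine the best value
of $\delta_n$.

As in \cite{BBI}, the proof studies the equivariant boundary map $\varphi$. Call a point of $\HH^n$ bad if
$\varphi$, seen from that point, is far from every M\"obius map. In \S\ref{sec:deficit} we show that the
deficit is comparable to the volume of the bad part of $M$. In \S\ref{sec:liouville} we prove a
quantitative Liouville theorem, which says roughly that around a bad point the bad set grows at least as
fast as a hyperplane. This growth rate corresponds exactly to the eigenvalue $n-2$. The borderline
case is treated in \S\ref{sec:proof}. There a limit of counterexamples produces an invariant measure on
piecewise M\"obius maps. The displacement function of the isometry comparing two pieces then gives a
preferred direction along their interface, which is incompatible with invariance.

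The threshold $n-2$ is familiar from the theorem of Li and Wang on ends of manifolds \cite{LW}. Our
Liouville theorem is a conformal relative of rigidity estimates for maps with small jump sets
\cite{CGP,CCF}, and we take from \cite{CCF} the idea of slicing along curves that miss the jumps. Playing
local rigidity against the expansion of small sets is an idea from the theory of high dimensional
expanders \cite{KKL}. The last step is an instance of the mass transport principle \cite{BS}.

\section{The Deficit and the Boundary Map}\label{sec:deficit}

\subsection{Notation and Definitions}

From now on $n\geq4$. The letters $c,C$ denote positive constants depending only on $n$, and further
dependence is shown by a subscript. We use the hyperboloid model in $\RR^{n+1}$, with Lorentz form
$\langle\cdot,\cdot\rangle$ and base point $o=(1,0)$, whose stabilizer is $K=\mathrm{SO}(n)$. Norms
$|\cdot|$ are Euclidean. A point $\theta$ of $S:=S^{n-1}=\partial\HH^n$ is identified, when convenient,
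with the null vector $(1,\theta)$, and we put $y_R(\theta)=(\cosh R,\theta\sinh R)$.

Let $\nu$ and $d$ be the round probability measure and the chordal metric on $S$. Let $\nu_x$ and $d_x$
be their images under an isometry taking $o$ to $x$. We write $A_Ru(x)$ for the mean of a function $u$ on
the sphere of radius $R$ about $x$.

For a measurable map $\varphi:S\to S$, an element $g\in G$ and a precision $0<\tau\leq1$, set
\[
e^g_\tau(x):=\int_S\min\Big\{1,\frac{d_x(g^{-1}\varphi(\xi),\xi)}{\tau}\Big\}\,d\nu_x(\xi)\,,
\qquad w_\tau(x):=\inf_{g\in G}e^g_\tau(x)\,.
\]
Since $d_y\leq e^{\dist(x,y)}d_x$ and $\nu_y\leq e^{(n-1)\dist(x,y)}\nu_x$, all these functions satisfy
the Harnack inequality
\begin{equation}\label{eq:harnack}
u(y)\leq e^{n\dist(x,y)}u(x)\,.
\end{equation}
Moreover $w_\tau\leq w_{\sigma\tau}\leq w_\tau/\sigma$ for $0<\sigma\leq1$. The function $w_\tau$ does not
change if $\varphi$ is postcomposed with an element of $G$. It is $\Gamma$-invariant if $\varphi$ is
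$\rho$-equivariant.

\begin{lemma}\label{lem:close}
For every $\eta>0$ there is $C_\eta$ such that the following holds for $\delta\leq1/C_\eta$. If
$g^{-1}\varphi(\xi)$ and $g'^{-1}\varphi(\xi)$ both lie within distance $\delta$ of $\xi$ for all $\xi$ in
a set of measure at least $\eta$, then $|g^{-1}g'-1|\leq C_\eta\delta$.
\end{lemma}

\begin{proof}
The set contains points with $|\xi_0\wedge\dots\wedge\xi_n|\geq c_\eta$, because this wedge product
vanishes only on a null subset of $S^{n+1}$. The group $G$ acts smoothly, freely and properly on the
manifold of linearly independent $(n+1)$-tuples in $S$. The tuple $(g'^{-1}\varphi(\xi_j))_j$ lies in a
compact subset of this manifold depending only on $\eta$, and $g^{-1}g'$ moves each of its entries by at
most $2\delta$.
\end{proof}

\subsection{The Natural Map}

Assume that $\Vol(\rho)>0$. Then $\rho$ is non-elementary, so there is a $\rho$-equivariant measurable map
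$\varphi:S\to S$, and $\varphi_*\nu$ has no atoms; see \cite[\S4]{BBI} or \cite[\S2]{FS}.

\begin{proposition}\label{prop:deficit}
There is $c_1>0$, depending only on $n$, such that
\[
c\int_Mw_1^2\;\leq\;D(\rho)\;\leq\;C\Vol\{w_1\geq c_1\}\,.
\]
\end{proposition}

\begin{proof}
All three terms are multiplicative in finite covers, so we may take $\Gamma$ torsion free. Let $B$ denote
the Busemann function. The natural map $F:\HH^n\to\HH^n$ of \cite{BCG95,FK} is the smooth
$\rho$-equivariant map sending $x$ to the unique solution $y$ of
\begin{equation}\label{eq:bar}
\int_S\nabla_yB(y,\varphi(\xi))\,d\nu_x(\xi)=0\,.
\end{equation}
Let $J$ be its signed Jacobian.

\emph{A pointwise estimate.} Normalize $x=F(x)=o$ and regard $\xi$ and $\varphi(\xi)$ as unit vectors of
$\RR^n$. Differentiating \eqref{eq:bar} gives
\[
(I-H)\,dF=(n-1)L\,,\qquad H=\int\varphi\varphi^{T}d\nu\,,\qquad L=\int\varphi\,\xi^{T}d\nu\,.
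\]
Write $\varphi(\xi)=nL\xi+r(\xi)$. Then $r$ is orthogonal to the linear functions, so $H=nLL^T+N$ with
$N=\int rr^Td\nu\geq0$. If $J\neq0$, then $H>0$ and
\[
J^2=\frac{(n-1)^{2n}\det H}{n^n\det(I-H)^2}\cdot\det(I-H^{-1}N)\,.
\]
As $H$ has trace one, the first factor is at most $1-c|H-I/n|^2$ by \cite[Appendix~B]{BCG95}. As
$N\leq H\leq I$, the second is at most $1-\|N\|$, where $\|N\|$ is the operator norm. Hence $|J|\leq1$ and
$|H-I/n|^2+\|N\|\leq C(1-J^2)$. If $J>0$, it follows that $nL$ is within $C\sqrt{1-J}$ of some $g\in K$,
and that $\int|\varphi(\xi)-g\xi|^2d\nu\leq C(1-J)$. Therefore
\begin{equation}\label{eq:pointwise}
w_1^2\leq C(1-J)\,,
\end{equation}
and this is trivial where $J\leq0$.

\emph{The integral of $J$.} We claim that $\int_MJ=\Vol(\rho)$, which is clear if $M$ is compact. In
general, $\Vol(\rho)$ is the integral of the Jacobian of any pseudodeveloping map \cite{KK}. One such map
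is equal to $F$ over a compact core $M'$, and over each cusp is the geodesic cone towards a point of
$\overline{\HH^n}$ fixed by the image of the cusp group. The volume of a cone is at most the area of its
base, so
\[
\Big|\Vol(\rho)-\int_{M'}J\Big|\leq\mathrm{Area}(\partial M')\,\sup\|\Lambda^{n-1}dF\|\,.
\]
Let $t_1\geq\dots\geq t_n$ be the eigenvalues of $H$. Since $nLL^T\leq H$, the singular values of $dF$
satisfy $s_j\leq C\sqrt{t_j}/(1-t_j)$. For $j\geq2$ we have $t_j\leq\min\{1/2,1-t_1\}$. Hence $s_1s_2s_3$
and $s_2,\dots,s_n$ are bounded, and so is $\Lambda^{n-1}dF$. Letting $M'$ exhaust $M$ proves the claim.
Thus $D(\rho)=\int_M(1-J)$, and \eqref{eq:pointwise} gives the first inequality.

\emph{The upper bound.} Let $\mathsf g$ be the hyperbolic metric and $\mathsf h=F^*\mathsf g-\mathsf g$.
Near $(x,x)$, the left hand sides of \eqref{eq:bar} for $g^{-1}\varphi$ and for the identity map differ by
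at most $Ce_1^g(x)$ in the $C^4$ norm. For the identity map the solution is $y=x$, and it is
non-degenerate. By the implicit function theorem, wherever $w_1$ is below a small constant we have $J>0$
and
\[
|\mathsf h|+|\nabla\mathsf h|+|\nabla^2\mathsf h|\leq Cw_1\,.
\]
On this region consider $\mathsf g_t=\mathsf g+t\mathsf h$, $0\leq t\leq1$, and the Einstein--Hilbert form
$\mathcal L_t=\big(\mathrm{Scal}_t+(n-1)(n-2)\big)\mathrm{vol}_t$. Its first variation is
\[
\partial_t\mathcal L_t=-\mathsf g_t(\mathcal G_t,\mathsf h)\,\mathrm{vol}_t+d\beta_t\,,\qquad
\mathcal G_t=\mathrm{Ric}_t-\tfrac12\big(\mathrm{Scal}_t+(n-1)(n-2)\big)\mathsf g_t\,,
\]
where $\beta_t$ is the contraction of $\mathrm{vol}_t$ with
$\mathrm{div}_t\mathsf h-\nabla_t\mathrm{tr}_t\mathsf h$. Both $\mathsf g_0$ and $\mathsf g_1$ are
hyperbolic, so $\mathcal G_0=\mathcal G_1=0$. Since $|\partial_t^2\mathcal G_t|\leq Cw_1^2$, we get
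$|\mathcal G_t|\leq Cw_1^2$. Also $\mathcal L_1-\mathcal L_0=2(n-1)(1-J)\mathrm{vol}_0$. Integrating in
$t$ we find
\[
(1-J)\,\mathrm{vol}_0=d\beta+O(w_1^3)\,,
\]
with $\beta$ a $\Gamma$-invariant form and $|\beta|\leq Cw_1$.

For small $c_1$, let $\chi$ be the function of $w_1$ that equals $1$ for $w_1\leq c_1$, equals $0$ for
$w_1\geq2c_1$, and is affine in between. By \eqref{eq:harnack}, $|d\chi|\leq2n$. The form $\chi\beta$ and
its differential are bounded and $M$ is complete of finite volume, so Stokes' theorem applies and gives
\[
D(\rho)=\int_M(1-J)\leq C\Vol\{w_1\geq c_1\}+Cc_1\int_Mw_1^2\,,
\]
with $C$ independent of $c_1$. If $c_1$ is small enough, the last term is at most $D(\rho)/2$ by the first
inequality.
\end{proof}

\section{A Quantitative Liouville Theorem}\label{sec:liouville}

No lattice is involved in this section. The point of the next result is that $C$ does not depend on $R$.

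\begin{proposition}\label{prop:mean}
For every $R\geq1$ there is $t_R>0$ such that for all measurable $\varphi:S\to S$, all $\tau\leq t_R$ and
all $x\in\HH^n$,
\begin{align}
w_\tau(x)&\leq Ce^R\,A_Rw_\tau(x)\,,\label{eq:mean1}\\
w_\tau(x)&\leq C\,A_Rw_\tau(x)\qquad\text{if }w_\tau(x)<t_R\,.\label{eq:mean2}
\end{align}
\end{proposition}

\begin{proof}
Take $x=o$ and put $h=e^{-R}$ and $\alpha=A_Rw_\tau(o)$. By \eqref{eq:harnack} we may assume that
$w_\tau>0$ everywhere. Identify the Lie algebra $\mathfrak g$ of $G$ with $\Lambda^2\RR^{n+1}$, and write
$X[\theta]$ for the value at $\theta\in S$ of the conformal vector field defined by $X\in\mathfrak g$. If
$X\wedge\theta=0$, then $X=\theta\wedge v$ for some $v$, and $X$ preserves the null line $\RR\theta$. By
linearity and $K$-equivariance,
\begin{equation}\label{eq:wedge}
|X[\theta]|\leq C|X\wedge\theta|\,.
\end{equation}

\emph{Linearization.} Let $\{\theta_j\}$ be a maximal $h$-separated subset of $S$, and let $B_j$ be the
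open ball of radius $2h$ about $\theta_j$. These balls cover $S$ with bounded multiplicity. Fix a
measurable choice of index $j(\xi)$ with $\xi\in B_{j(\xi)}$. Put $y_j=y_R(\theta_j)$ and
$\epsilon_j=w_\tau(y_j)$, and choose $g_j$ with $e^{g_j}_\tau(y_j)\leq2\epsilon_j$. For $\theta\in B_j$ we
have $\dist(y_R(\theta),y_j)\leq C$, so \eqref{eq:harnack} gives
\begin{equation}\label{eq:sum}
\sum_j\epsilon_jh^{n-1}\leq C\alpha\,.
\end{equation}

Call $j$ \emph{good} if $\epsilon_j\leq c_0$, where $c_0$ is a small constant. Let $j$ be good and
$\theta\in B_j\cap B_{j'}$. Let $a$ be the translation from $o$ to $y_R(\theta)$. Markov's inequality and
Lemma~\ref{lem:close}, applied at the point $y_R(\theta)$ with $\eta=1/2$ and $\delta=C\tau\epsilon_j$,
show that $g_j^{-1}g_{j'}=\exp Y$ with $|\mathrm{Ad}(a)^{-1}Y|\leq C\tau\epsilon_j$. Now $a$ multiplies
$(1,\pm\theta)$ by $h^{\mp1}$, fixes the vectors orthogonal to both, and contracts $S$ at $\theta$ by the
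factor $h$. Therefore $|Y|\leq Ch^{-1}\tau\epsilon_j$ and
\begin{equation}\label{eq:step}
|Y\wedge\theta|\leq C\tau\epsilon_j\,,\qquad|Y[\theta]|\leq Ch\tau\epsilon_j\,.
\end{equation}

We shall choose a good index $j_0$ below, and we postcompose $\varphi$ so that $g_{j_0}=1$. Suppose that
$j$ is joined to $j_0$ by a chain of good indices in which consecutive balls meet. The number of balls is
at most $C_R$, so for $t_R$ small $X_j:=\log g_j$ is defined and $|X_j|\leq C_R\tau\alpha$. For two such
indices whose balls meet we have $X_{j'}-X_j=Y+O(|X_j||Y|)$. Hence, after decreasing $t_R$, the estimates
\eqref{eq:step} hold with $X_{j'}-X_j$ in place of $Y$. Write $X(\xi)=X_{j(\xi)}$ when this is defined.

Let $X\in\mathfrak g$ satisfy $|X|\leq C_R\tau\alpha$. If $t_R$ is small, $X(\xi)$ is defined and
$j=j(\xi)$, then
\[
d(\exp(-X)\varphi(\xi),\xi)\leq C\,d(g_j^{-1}\varphi(\xi),\xi)+C\,|(X(\xi)-X)[\xi]|+\tau\alpha\,,
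\]
where the last term absorbs the quadratic errors. For $\xi\in B_j$ we have
$d(\cdot,\xi)\leq Cd_{y_j}(\cdot,\xi)$, and on $B_j$ we have $\nu\leq Ch^{n-1}\nu_{y_j}$. With
\eqref{eq:sum} this yields
\begin{equation}\label{eq:reduction}
w_\tau(o)\leq C\alpha+C\int_S\min\big\{1,\tau^{-1}|(X(\xi)-X)[\xi]|\big\}\,d\nu(\xi)\,,
\end{equation}
where the integrand is taken to be $1$ if $X(\xi)$ is undefined. It remains to choose $j_0$ and $X$.

\emph{Proof of \eqref{eq:mean2}.} If $w_\tau(o)<t_R$, then every index is good by \eqref{eq:harnack}, and
any $j_0$ will do. Let $\{\chi_j\}$ be a partition of unity subordinate to $\{B_j\}$ with
$|\nabla\chi_j|\leq C/h$, and put $v=\sum\chi_jX_j[\cdot]$. Let $\mathcal Sv$ be the trace-free symmetric
part of $\nabla v$. The kernel of $\mathcal S$ is $\mathfrak g$, so \eqref{eq:step} gives
\[
|v-X_j[\cdot]|\leq Ch\tau\epsilon_j\,,\qquad|\mathcal Sv|\leq C\tau\epsilon_j\qquad\text{on }B_j\,.
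\]
Let $X$ be the orthogonal projection of $v$ on $\ker\mathcal S$. The symbol of $\mathcal S$ is injective,
so $v-X[\cdot]=(\mathcal S^*\mathcal S)^{-1}\mathcal S^*(\mathcal Sv)$. The operator
$(\mathcal S^*\mathcal S)^{-1}\mathcal S^*$ has order $-1$ and is therefore bounded on $L^1$. Hence
$\|v-X[\cdot]\|_1\leq C\tau\alpha$, and \eqref{eq:reduction} gives \eqref{eq:mean2}.

\emph{Proof of \eqref{eq:mean1}.} Put $\delta=\alpha/h$. Since $w_\tau\leq1$, we may assume that $\delta$
is smaller than a given constant. For distinct $\xi,\eta,\zeta\in S$, let $E(\xi,\eta,\zeta)$ be the sum
of the $\epsilon_j$ over all balls $B_j$ meeting the circle through these three points. The
$2h$-neighborhood of a circle has measure at most $Ch^{n-2}$. By rotation invariance, the circle through
three random points thus meets a given $B_j$ with probability at most $Ch^{n-2}$. By \eqref{eq:sum}, the
mean of $E$ is at most $C\delta$. Markov's inequality now provides $\xi_0,\dots,\xi_n\in S$ with
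\[
|\xi_0\wedge\dots\wedge\xi_n|\geq c\,,\qquad E(\xi_a,\xi_b,\xi_m)\leq C\delta\,,\qquad
\int_SE(\xi)\,d\nu(\xi)\leq C\delta
\]
for all distinct $a,b,m$, where $E(\xi):=\sum_{a<b}E(\xi,\xi_a,\xi_b)$. Take $j_0=j(\xi_0)$. Then all the
$X(\xi_a)$ are defined, and so is $X(\xi)$ whenever $E(\xi)\leq c_0$.

Suppose that $E(\xi,\eta,\zeta)\leq c_0$ and that $X(\eta)$ is defined. Join $j(\xi)$ to $j(\eta)$ by a
chain of distinct indices in which consecutive balls share a point $\theta$ of the circle. Such a $\theta$
is a linear combination of $\xi,\eta,\zeta$, so $\xi\wedge\eta\wedge\zeta=\theta\wedge\beta$ with
$|\beta|\leq C$. Summing the first estimate in \eqref{eq:step} along the chain gives
\begin{equation}\label{eq:circle}
|(X(\xi)-X(\eta))\wedge\xi\wedge\eta\wedge\zeta|\leq C\tau E(\xi,\eta,\zeta)\,.
\end{equation}
This is an inequality in $\Lambda^5\RR^{n+1}$, and it would be empty for $n=3$.

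Write $X(\xi_a)=\sum_{p<q}X_a^{pq}\,\xi_p\wedge\xi_q$. Given four distinct indices $a,b,p,q$ there is a
fifth one $m$, and \eqref{eq:circle} for $\xi_a,\xi_b,\xi_m$ shows that
$|X_a^{pq}-X_b^{pq}|\leq C\tau\delta$. Define $X$ by $X^{pq}:=X_a^{pq}$, choosing for each pair $p<q$ some
$a\notin\{p,q\}$. Then $|X|\leq C_R\tau\alpha$ and
\[
|(X(\xi_a)-X)\wedge\xi_a|\leq C\tau\delta\qquad\text{for all }a\,.
\]
If $E(\xi)\leq c_0$, this and \eqref{eq:circle} give
\[
|(X(\xi)-X)\wedge\xi\wedge\xi_a\wedge\xi_b|\leq C\tau(\delta+E(\xi))\qquad\text{for all }a\neq b\,.
\]
In dimension $n+1\geq5$ a $3$-vector is determined by its wedge products with $2$-vectors. Hence
$|(X(\xi)-X)\wedge\xi|\leq C\tau(\delta+E(\xi))$. By \eqref{eq:wedge}, the integrand in
\eqref{eq:reduction} is at most $C(\delta+E(\xi))$, and this bound is trivial when $E(\xi)>c_0$. So
$w_\tau(o)\leq C\delta$, which is \eqref{eq:mean1}.
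\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose that the theorem fails. Then for every $k\geq1$ there are a lattice $\Gamma_k$ and a
representation $\rho_k$, not conjugate to the embedding, such that
\begin{equation}\label{eq:contra}
\int_{M_k}|\nabla f|^2\geq\Big(n-2-\frac1k\Big)\int_{M_k}f^2
\end{equation}
for every bounded Lipschitz $f$ with $\Vol\{f\neq0\}\leq kD(\rho_k)$. By volume rigidity $D(\rho_k)>0$.
The function $f=1$ violates \eqref{eq:contra}, so $D(\rho_k)<\Vol(M_k)$. After conjugating by a reflection
if necessary, we have $\Vol(\rho_k)>0$.

We reach a contradiction in four steps. The first constructs a limit measure on a space of boundary data.
The second lets the precision tend to zero. The third shows that the limiting data describe piecewise
M\"obius maps, and the fourth shows that such maps carry no invariant measure of this kind.

We shall record the relative position of two M\"obius maps by a quadratic form. For $a\in G$ put
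\begin{equation}\label{eq:q}
q_a(y):=\langle y-ay,y\rangle=\tfrac12\langle ay-y,ay-y\rangle\,.
\end{equation}
On $\HH^n$ this is $\cosh\dist(y,ay)-1$. Call a quadratic form \emph{basic} if it is a positive multiple of
\[
\langle y,v_1\rangle^2+\langle y,v_2\rangle^2\qquad\text{or}\qquad\langle y,\xi\rangle\langle y,\eta\rangle\,,
\]
where $v_1,v_2$ are orthonormal spacelike vectors and $\xi,\eta\in S$. Let $\mathcal Q$ be the set of rays
$[q]=\RR_{>0}\,q$, where $q$ is a non-empty sum of at most $n$ basic forms.

\begin{lemma}\label{lem:forms}
\begin{enumerate}
\item[(a)] $\mathcal Q$ is compact and contains $[q_a]$ for every $a\in G\smallsetminus\{1\}$.
\item[(b)] If $a_k\neq1$ and $|a_k'-a_k|=o(|a_k-1|)$, then $[q_{a_k}]$ and $[q_{a_k'}]$ have the same
limits.
\item[(c)] For $[q]\in\mathcal Q$ and $R\geq1$ we have
$\nu\{\theta:q(y_R(\theta))\leq q(o)\}\leq Ce^{-3R/2}$.
\end{enumerate}
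\end{lemma}

\begin{proof}
Up to the action of $K$, a form of the first kind has $v_1=(\sinh r,\cosh r,0,\dots)$ and
$v_2=(0,0,1,0,\dots)$ with $r\geq0$. As $r\to\infty$ its ray tends to that of a form
$\langle y,\xi\rangle^2$. So the basic rays form a compact set. Basic forms are non-negative on $\HH^n$,
so there is no cancellation in their sums, and $\mathcal Q$ is compact. The normal form of $a$ splits
$\RR^{n+1}$ orthogonally into a fixed subspace, spacelike planes on which $a$ is a rotation, and at most
one hyperbolic or unipotent block. Here we use $\det a=1$. Each non-trivial block contributes a basic form
to $q_a$, which proves (a).

For (b), note that $|q_a|$ is comparable to $\min\{|a-1|,|a-1|^2\}$. For large $a$ this follows by
evaluating at $o$. Near the identity it holds because $X^2\neq0$ for $0\neq X\in\mathfrak g$. In between
it holds by compactness. The two expressions in \eqref{eq:q} now give
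$|q_{a_k'}-q_{a_k}|=o(|q_{a_k}|)$.

For (c), the inequality $q(y)\leq q(o)$ implies the same inequality for one of the summands, so let $q$ be
basic. Put $h=e^{-R}$. For the first kind, normalized as above, the inequality implies
$|\theta_1-\tanh r|\leq Ch$ and $|\theta_2|\leq Che^r$. It also gives
$\theta_2^2\leq1-\theta_1^2\leq C(e^{-2r}+h)$, and the last two bounds together show that
$|\theta_2|\leq C\sqrt h$. For the second kind, one of the two factors has absolute value at most $1$.
After a rotation this gives $1-\theta_1\leq Ch$, and again $|\theta_2|\leq C\sqrt h$. In both cases
$(\theta_1,\theta_2)$ lies in a rectangle of area $Ch^{3/2}$. The density of $(\theta_1,\theta_2)$ is
proportional to $(1-\theta_1^2-\theta_2^2)^{(n-4)/2}$, which is bounded.
\end{proof}

\subsection*{Step 1: An Invariant Measure on Boundary Data}

Let $\mathcal F$ be the space of sequences $\mathbf u=(u_l)_{l\geq0}$ of functions $\HH^n\to[0,1]$
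satisfying \eqref{eq:harnack}. With locally uniform convergence in each entry, it is compact and
metrizable. Given $(\varphi,\tau)$ and $g\in G$, put $\mathbf e^g=(e^g_{2^{-l}\tau})_{l\geq0}$, and let
\[
\omega(\varphi,\tau):=\overline{\big\{(\mathbf e^g,\mathbf e^{g'},[q_{g^{-1}g'}]):g\neq g'\big\}}
\subset\mathcal F\times\mathcal F\times\mathcal Q\,.
\]
The non-empty compact subsets of this product form a compact metrizable space for the Hausdorff topology,
and $G$ acts on it continuously. We have
$\omega(g_1\circ\varphi\circ g_2^{-1},\tau)=g_2\,\omega(\varphi,\tau)$. Let $\Omega_\tau$ be the closure
of the set of all $\omega(\varphi,\sigma)$ with $\sigma\leq\tau$, and let
$\Omega_0=\bigcap_{\tau>0}\Omega_\tau$.

A $K$-invariant function $f$ on $\Omega_1$ gives, for each $\omega$, a function
$f(\omega;go):=f(g^{-1}\omega)$ on $\HH^n$. In this way $A_R$ and the non-negative Laplacian $\Delta$ act
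on such functions. Define
\[
W_l(\omega;x):=\min\{u_l(x):(\mathbf u,\mathbf u',[q])\in\omega\}\,.
\]
These functions are continuous, they equal $w_{2^{-l}\tau}(x)$ at $\omega(\varphi,\tau)$, and
$W_l\leq W_{l+1}\leq2W_l$. By \eqref{eq:harnack} the open set $\Omega:=\{W_0>0\}\subset\Omega_1$ is
$G$-invariant. It is exhausted by the compact sets $\{W_0\geq t\}$, $t>0$.

Let $\mu$ be a $G$-invariant Radon measure on $\Omega$. On $L^2(\mu)^K$ the operator $\Delta$ is
self-adjoint and $A_R=\Phi_\Delta(R)$, where $\Phi_\lambda$ is the spherical function
\[
\Phi_{s(n-1-s)}(R)=\int_S(\cosh R-\theta_1\sinh R)^{-s}\,d\nu(\theta)\,.
\]
We call $\mu$ \emph{admissible} if $\Delta\geq n-2$. Equivalently,
\begin{equation}\label{eq:admissible}
\int f\,\Delta f\,d\mu\geq(n-2)\int f^2\,d\mu
\end{equation}
for every convolution $f$ of a function in $C_c^\infty(K\backslash G/K)$ with a function in
$C_c(\Omega)^K$. For such $f$ both $f$ and $\Delta f$ lie in $C_c(\Omega)$, so admissibility passes to
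vague limits.

The eigenvalue $n-2$ corresponds to $s=1<(n-1)/2$. Hence $e^R\Phi_{n-2}(R)$ converges to a constant
$\kappa>0$, while for $\lambda>n-2$ we have $|\Phi_\lambda|\leq\Phi_{n-2}$ and $e^R\Phi_\lambda(R)\to0$.
For admissible $\mu$ the spectral theorem therefore gives
\begin{equation}\label{eq:spectral}
\|A_R\|\leq Ce^{-R}\,,\qquad e^RA_R\longrightarrow\kappa P\quad\text{strongly as }R\to\infty\,,
\end{equation}
where $P$ is the orthogonal projection on $\ker(\Delta-(n-2))$.

\begin{lemma}\label{lem:measure}
There is a non-zero admissible measure $\mu$, concentrated on $\Omega_0$, with $W_0\in L^2(\mu)$.
\end{lemma}

\begin{proof}
Fix $\tau$, and let $\varphi_k$ be the boundary map of $\rho_k$. The point $\omega(\varphi_k,\tau)$ is
fixed by $\Gamma_k$. Push forward by its orbit map the invariant measure on $G/\Gamma_k$ of total mass
$\Vol(M_k)/D(\rho_k)$, and let $\mu_{k,\tau}$ be the restriction of the result to $\Omega$. Since
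$w_1\leq w_\tau\leq w_1/\tau$, Proposition~\ref{prop:deficit} gives
\[
\int W_0^2\,d\mu_{k,\tau}\leq C\tau^{-2}\,,\qquad\mu_{k,\tau}\{W_0\geq c_1\}\geq c\,.
\]
So a subsequence converges vaguely to a non-zero invariant measure $\mu_\tau$, concentrated on
$\Omega_\tau$, with $W_0\in L^2(\mu_\tau)$. A test function $f$ as in \eqref{eq:admissible} induces on
$M_k$ a smooth function with bounded derivatives. It vanishes outside a set $\{w_\tau\geq t\}$, with $t>0$
independent of $k$, and this set has volume at most $C(t\tau)^{-2}D(\rho_k)$. Thus \eqref{eq:contra}
applies for large $k$, and $\mu_\tau$ is admissible.

By \eqref{eq:spectral} we can fix $R$, depending only on $n$, such that the operator $CA_R$ in
\eqref{eq:mean2} has norm at most $1/2$ for every admissible measure. Let $\tau\leq t_R$. By continuity,
$W_0\leq CA_RW_0$ on $\Omega_\tau\cap\{W_0<t_R\}$. Hence in $L^2(\mu_\tau)$,
\[
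\|W_0\|\leq\tfrac12\|W_0\|+\mu_\tau\{W_0\geq t_R\}^{1/2}\,.
\]
Rescale $\mu_\tau$ so that $\|W_0\|=1$. Then $\mu_\tau\{W_0\geq t_R\}\geq1/4$, and any vague limit of
these measures as $\tau\to0$ has the required properties.
\end{proof}

\subsection*{Step 2: Letting the Precision Tend to Zero}

Put $W_\infty=\sup_lW_l\leq1$.

\begin{lemma}\label{lem:infty}
The measure in Lemma~\ref{lem:measure} can be chosen so that $W_\infty\in L^2(\mu)$.
\end{lemma}

\begin{proof}
By \eqref{eq:mean1} we have $W_l\leq Ce^RA_RW_l$ on $\Omega_0$, for all $l$ and all $R\geq1$. Letting
$R\to\infty$ and writing $f_l=PW_l$, we obtain
\[
W_l\leq Cf_l\qquad\mu\text{-almost everywhere}\,,
\]
with $C$ independent of $l$. In particular $f_0>0$. By \eqref{eq:spectral}, $P$ preserves positivity.
Consider the finite measure $m=f_0^2\mu$ and the operator $\mathbb Eu=P(f_0u)/f_0$ on $L^2(m)^K$. This is
an orthogonal projection that preserves positivity and fixes the constants. Its range is thus a closed
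sublattice containing the constants, so $\mathbb E$ is the conditional expectation on a $\sigma$-algebra
$\mathcal I$.

The functions $b_l:=f_l/f_0=\mathbb E(W_l/f_0)$ are $\mathcal I$-measurable, at least $1$, and increasing
in $l$. Let $Z\in\mathcal I$ be the set where they tend to infinity. Then
\[
m(Z)=\int_Z\frac{W_l}{b_lf_0}\,dm\leq\int_Z\min\Big\{C,\frac1{b_lf_0}\Big\}\,dm\longrightarrow0
\]
by dominated convergence. Hence for some finite $b$ the set $Y=\{\sup_lb_l\leq b\}\in\mathcal I$ has
positive measure, and $W_\infty\leq Cbf_0$ on $Y$.

The function $1_Yf_0$ lies in the range of $P$, so it is an eigenvector of every $A_R$. For $g\in G$ and
$R=\dist(o,go)$, the $K$-invariance of the functions involved gives
\[
\int g(1_Yf_0)\cdot1_{Y^c}f_0\,d\mu=\int A_R(1_Yf_0)\cdot1_{Y^c}f_0\,d\mu=0\,.
\]
Thus $Y$ is $G$-invariant modulo null sets, and we replace $\mu$ by its restriction to $Y$.
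\end{proof}

By \eqref{eq:spectral} and Fatou's lemma, $\mu$-almost every $\omega$ now satisfies
\begin{equation}\label{eq:typical}
\omega\in\Omega_0\,,\qquad W_\infty(\omega)>0\,,\qquad
\liminf_{R\to\infty}e^RA_RW_\infty(\omega)<\infty\,.
\end{equation}

\subsection*{Step 3: The Limit Is Piecewise M\"obius}

For $\mathbf u\in\mathcal F$ put $p_{\mathbf u}=1-\sup_lu_l$. A \emph{piece} of $\omega$ is a non-zero
function $p_{\mathbf u}$, where $\mathbf u$ occurs in a triple of $\omega$. A \emph{mark} of a pair of
pieces $(p,p')$ is a ray $[q]$ such that $\omega$ contains a triple $(\mathbf u,\mathbf u',[q])$ with
$p_{\mathbf u}=p$ and $p_{\mathbf u'}=p'$. We write $\Per(E)$ for the total variation of the indicator
function of $E\subset S$, and $p^R(\theta)=p(y_R(\theta))$.

\begin{lemma}\label{lem:pieces}
Let $\omega$ satisfy \eqref{eq:typical}. Its pieces are the functions $p_j(x)=\nu_x(E_j)$, where
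$\{E_j\}_{j\geq0}$ is a finite or countable partition of $S$ into at least two sets of positive measure,
with $\sum_j\Per(E_j)<\infty$. Moreover
\begin{equation}\label{eq:pairs}
\sum_{j\neq j'}p_jp_{j'}\leq2W_\infty(\omega;\cdot)\,,
\end{equation}
and each pair of distinct pieces has exactly one mark.
\end{lemma}

\begin{proof}
Write $\omega=\lim\omega(\psi_k,\tau_k)$ with $\tau_k\to0$. In this proof, limits in $k$ and the symbol
$o(\cdot)$ refer to a fixed non-principal ultrafilter. The points of $\omega$ are exactly the limits of
the triples built from $(\psi_k,\tau_k)$ and two sequences $g_k\neq g_k'$.

For a sequence $(g_k)$ let
\[
E_k^l=\{\xi:d(g_k^{-1}\psi_k(\xi),\xi)\leq2^{-l}\tau_k\}\,.
\]
The weak-$*$ limits in $k$ of the indicator functions of these sets decrease with $l$ to a function
$\chi:S\to[0,1]$. For fixed $x$ the metrics $d_x$ and $d$ are comparable, so
$\mathbf u=\lim\mathbf e^{g_k}$ satisfies $p_{\mathbf u}(x)=\int\chi\,d\nu_x$. In particular pieces are
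harmonic functions.

Let $(g_k')$ be a second sequence, with corresponding $E_k'^{\,l}$ and $\chi'$. If
$|g_k^{-1}g_k'-1|=o(\tau_k)$, we call the two sequences \emph{equivalent}; in this case $\chi=\chi'$.
Otherwise Lemma~\ref{lem:close} gives $\lim_l\lim_k\nu(E_k^l\cap E_k'^{\,l})=0$. So the functions $\chi$
attached to finitely many pairwise inequivalent sequences have sum at most $1$. It follows that there are
at most countably many pieces $p_j$, with boundary values $\chi_j$, and that $\sum p_j\leq1$.

Since $\omega$ is compact and $u_l(x)$ increases with $l$, the minimum defining $W_l$ commutes with the
limit in $l$. Hence $W_\infty(\omega;x)=1-\max_jp_j(x)$, the maximum being $0$ if there are no pieces.
This gives
\[
1-\sum_jp_j\leq W_\infty\,,\qquad\sum_jp_j(1-p_j)\leq2W_\infty\,.
\]
Now $p_j^R\to\chi_j$ in $L^1(S)$, while $A_RW_\infty(\omega)\to0$ along a sequence. Therefore
$\sum p_j=1$, each $\chi_j$ is the indicator function of a set $E_j$, and \eqref{eq:pairs} holds. There
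are at least two pieces because $W_\infty(\omega)>0$. The Poisson formula gives
$|\nabla p_j|\leq(n-1)\min\{p_j,1-p_j\}$, so that on $S$
\begin{equation}\label{eq:gradient}
|\nabla p_j^R|\leq Ce^R\,p_j^R(1-p_j^R)\,.
\end{equation}
By lower semicontinuity of the total variation,
$\sum_j\Per(E_j)\leq C\liminf e^RA_RW_\infty(\omega)<\infty$.

Two distinct pieces come from inequivalent sequences $(g_k)$ and $(g_k')$. Put $a_k=g_k^{-1}g_k'$. Then
$\lim[q_{a_k}]$ is a mark. Two sequences giving the same piece $p_j$ must be equivalent, since otherwise
$2\chi_j\leq1$. So any other mark of the same pair is $\lim[q_{a_k'}]$, where $a_k'$ is obtained by
multiplying $a_k$ on both sides by elements of the form $1+o(\tau_k)$. As $|a_k-1|/\tau_k$ is bounded away
from zero, $|a_k'-a_k|=o(|a_k-1|)$. The two marks agree by Lemma~\ref{lem:forms}(b).
\end{proof}

\subsection*{Step 4: Mass Transport Along the Interfaces}

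For $\omega\in\Omega_0$ and $x,y\in\HH^n$, define
\[
T(\omega;x,y):=\sum_{p\neq p'}\big(p(x)p'(x)\big)^2\big(p(y)p'(y)\big)^2\,,
\]
where the sum runs over ordered pairs of distinct pieces. Let $T^+(\omega;x,y)$ be the same sum,
restricted to the pairs having a mark $[q]$ with $q(y)\leq q(x)$. Both functions are invariant under the
diagonal action of $G$. They are universally measurable: either one exceeds a given number if and only if
there are finitely many triples in $\omega$ satisfying a Borel condition, and this defines an analytic set.
Put
\[
T_R(\omega):=\int_ST(\omega;o,y_R(\theta))\,d\nu(\theta)\,.
\]

\begin{lemma}\label{lem:lower}
If $\omega$ satisfies \eqref{eq:typical}, then $\liminf_{R\to\infty}e^RT_R(\omega)>0$.
\end{lemma}

\begin{proof}
Truncate $p_0^R$ at the levels $1/3$ and $2/3$. Then \eqref{eq:gradient} and lower semicontinuity give
\[
\liminf_{R\to\infty}e^R\,\nu\{1/3\leq p_0^R\leq2/3\}\geq c\Per(E_0)>0\,.
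\]
For an integer $N$, let $E=\bigcup_{j>N}E_j$ and $t=\sum_{j>N}p_j$. The function $t^R$ is the convolution
of $1_E$ with the Poisson kernel, whose first moment is at most $Ce^{-R}$. Hence
$\|t^R-1_E\|_1\leq Ce^{-R}\Per(E)$, and
\[
e^R\,\nu\{1/6\leq t^R\leq2/3\}\leq C\sum_{j>N}\Per(E_j)\,.
\]
Choose $N$ so that the right hand side is less than $\frac c2\Per(E_0)$. For large $R$, the set where
$1/3\leq p_0^R\leq2/3$ and $t^R<1/6$ then has measure at least $c_\omega e^{-R}$. At each of its points we
have $p_j^R\geq1/(6N)$ for some $1\leq j\leq N$. Since $p_j(o)>0$ for all $j$, the lemma follows.
\end{proof}

On the other hand, $\int T^+(\omega;x,y)\,d\mu(\omega)$ is a $G$-invariant function of $(x,y)$. It is
symmetric, because some element of $G$ exchanges $x$ and $y$. Every pair of distinct pieces has a mark, so
$T(\omega;x,y)\leq T^+(\omega;x,y)+T^+(\omega;y,x)$. Using the uniqueness of marks,
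Lemma~\ref{lem:forms}(c) and \eqref{eq:pairs}, we obtain
\begin{align*}
\int T_R\,d\mu&\leq2\iint T^+(\omega;o,y_R(\theta))\,d\nu(\theta)\,d\mu(\omega)\\
&\leq Ce^{-3R/2}\int\sum_{p\neq p'}\big(p(o)p'(o)\big)^2\,d\mu
\;\leq\;Ce^{-3R/2}\int W_\infty^2\,d\mu\,.
\end{align*}
The last integral is finite by Lemma~\ref{lem:infty}. By Fatou's lemma, $\liminf e^RT_R=0$ almost
everywhere. Since $\mu\neq0$, this contradicts Lemma~\ref{lem:lower}, and Theorem~\ref{thm:main} is
proved.\qed

\section{Consequences and an Example}

\begin{proof}[Proof of Theorem~\ref{thm:gap} and Corollaries~\ref{cor:congruence} and~\ref{cor:degree}]
Suppose that $\rho$ is not conjugate to $i$. Let $f$ be given by Theorem~\ref{thm:main} and put
$U=\{f\neq0\}$. By the Cauchy--Schwarz inequality,
\[
\int_M|\nabla f|^2\geq(n-2)\Big(\int_Mf^2-\frac{(\int_Mf)^2}{\Vol(M)}\Big)
\geq(n-2)\Big(1-\frac{\Vol(U)}{\Vol(M)}\Big)\int_Mf^2\,.
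\]
Hence $\Vol(U)\geq\delta_n\Vol(M)/(n-2)$, and Theorem~\ref{thm:gap} holds with
$\varepsilon_n=\delta_n/((n-2)C_n)$. Corollary~\ref{cor:congruence} follows from the bound of \cite{BC}.
In Corollary~\ref{cor:degree}, the map induces a representation whose volume is its degree times
$\Vol(N)$. If this representation is conjugate to $i$, the conjugating isometry descends to a local
isometry $M\to N$, which is homotopic to the given map because $N$ is aspherical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inj}]
The open set $U=\{f\neq0\}$ contains a smooth compact domain, possibly all of $M$, whose lowest Dirichlet
eigenvalue is less than $n-2$. Extend the corresponding non-negative eigenfunction by zero. We get a
Lipschitz function $u\geq0$ with $\Delta u\leq(n-2)u$ in the weak sense. Normalize $u$ to have maximum
$1$, attained at $x$. Comparison with the positive radial solution $\Phi_{n-2}$ gives
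$A_tu(x)\geq\Phi_{n-2}(t)\geq e^{-t}$. The ball of radius $r$ about $x$ is embedded, so
\[
C_nD(\rho)\geq\Vol(U)\geq\int_{B(x,r)}u\geq c\int_0^re^{-t}\sinh^{n-1}t\,dt\geq ce^{(n-2)r}\,.\qedhere
\]
\end{proof}

Finally we show that the spectral condition in Theorem~\ref{thm:gap} cannot be replaced by an arbitrary
positive lower bound on $\lambda_1$. The construction is the familiar one of bending through the angle
$\pi$; see \cite{JM}.

\begin{proposition}\label{prop:fold}
For every $n\geq4$ there are closed arithmetic hyperbolic $n$-manifolds $M_k$ with
$\inf_k\lambda_1(M_k)>0$ and $\Vol(M_k)\to\infty$, and representations $\rho_k:\pi_1(M_k)\to G$ whose
deficit is positive and independent of $k$.
\end{proposition}

\begin{proof}
There is a closed oriented arithmetic manifold $N$ containing two disjoint two-sided totally geodesic
hypersurfaces whose union does not separate \cite{JM,Lubotzky}. They define a surjection from $\pi_1(N)$
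onto the free group of rank two. Let $M_k$ be the covers of $N$ corresponding to finite quotients of this
free group whose Cayley graphs form an expander family without loops. By \cite{Brooks},
$\inf_k\lambda_1(M_k)>0$.

The manifold $M_k$ is a union of copies of $N$ cut along the two hypersurfaces. Let $V$ be one of these
copies. The lifts of $\partial V$ are disjoint hyperplanes. Folding $\HH^n$ along all of them gives a
continuous map $\HH^n\to\HH^n$ that is isometric on each complementary region, reverses orientation over
$V$, and preserves it elsewhere. This map is unique up to postcomposition with an element of $G$, so it is
equivariant for a representation $\rho_k$. Integrating its Jacobian gives
$\Vol(\rho_k)=\Vol(M_k)-2\Vol(N)$.
\end{proof}

\end{document}
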